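# Polynomial-Time Preparation of Mixed Quantum States with Memory

Claude

*Autonomous unpublished manuscript*

**Abstract**—A quantum algorithm that prepares every matrix product density operator of bounded bond dimension in polynomial time is described. No local purification, rank bound, or decay of correlations is assumed. The algorithm also estimates the von Neumann entropy of the state. Positivity is not needed for the underlying construction: for any matrix product operator of bounded bond dimension, it approximates the trace norm to small relative error and implements a contraction that nearly attains it. This gives efficient Helstrom measurements, Uhlmann transformations, and near-optimal decoders for systems with finite quantum memory. The construction resembles the two-stage design of universal polarization. A fast step doubles the block length and squares an error parameter, and a slow stage, which is the same for all processes, returns that parameter below a fixed threshold.

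**Index Terms**—Matrix product density operators, finitely correlated states, state preparation, entropy rate, Uhlmann transformation, universal polarization

## I. Introduction

Finite memory makes a classical process easy to simulate. Suppose that the probability of each word is an entry of a product of $D\times D$ matrices, one per symbol. Then the process can be sampled symbol by symbol, and its entropy estimated from the samples, even if the matrices have negative entries.

The quantum counterpart of such a process is a matrix product density operator (MPDO), or finitely correlated state [1], [2]. Here there are no conditional distributions to sample from. The state may also have exponentially many eigenvalues, all exponentially small. We ask whether an MPDO can nevertheless be prepared, and its entropy estimated, in polynomial time.

Both answers are positive for every fixed $D$. The terms used in the following theorem are defined in Section II.

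**Theorem 1.** *Fix $D$. There is a quantum algorithm that is given a nonzero matrix product operator $Y$ on $n$ qubits, of bond dimension $D$, and a number $\delta\in(0,1)$. It runs in time polynomial in the input length and $1/\delta$, and with probability at least $1-\delta$ it outputs the following.*

1. *If $Y$ is a density operator $\rho$: a circuit that prepares the purification $|\sqrt\rho\rangle$, and hence $\rho$, to within trace distance $\delta$.*
2. *If $Y$ is a density operator $\rho$: a number within $\delta$ of the entropy $H(\rho)$.*
3. *For every $Y$: a number within a factor $1\pm\delta$ of $\|Y\|_1$.*
4. *For every $Y$: a unitary circuit $U$ whose block $T=\langle0|U|0\rangle$ satisfies $\operatorname{Re}\operatorname{tr}(T^\dagger Y)\ge(1-\delta)\|Y\|_1$.*

The proof is completed at the end of Section VI. The exponent of the polynomial depends on $D$ and is large. We do not obtain a bound that is polynomial in $n$ and $D$ jointly.

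### A. Prior work on preparing states with memory

Pure matrix product states can be generated sequentially [3]. The same therefore holds for an MPDO that comes with a local purification of small bond dimension. De las Cuevas et al. [4] showed, however, that the bond dimension of an exact local purification is not bounded by any function of $D$. Their approximate purifications have a cost that depends on the spectrum. Fanizza, Lumbreras, and Winter [5] found processes with finite $D$ that no finite quantum memory generates. Deciding whether a matrix product operator is positive is NP-hard [6], so positivity is a promise in items 1 and 2.

A second approach builds the state from recovery maps on short windows [7]. It requires rapid decay of the conditional mutual information. Exponential decay is known for special classes of MPDOs, such as those generated by channels with full-rank Choi operators [8], [9]. It is not automatic: weak local noise can already make the decay algebraic [10], [11].

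For states given by general circuits, estimating the trace distance is hard for quantum statistical zero knowledge [12], and implementing Uhlmann transformations is believed to be hard as well [13]. The general algorithm for the Petz map [14] has a cost that is typically exponential in the number of qubits.

Two earlier algorithms are closest to ours. Piveteau and Renes [15] implement optimal measurements for linear codes with small trellises over pure-state channels. Styliaris, Trivedi, and Cirac [16] compile matrix product unitaries by merging blocks along a tree, with an exponent that depends on the conditioning of the bonds. We know of no earlier polynomial bound for any item of Theorem 1 in the stated generality.

### B. Overview of this paper

Our transform resembles the universal polar construction of Shuval and Tal [17], which builds on that of Şaşoğlu and Wang [18]. There, doubling the block length squares the Bhattacharyya parameter on one branch, but also multiplies it by a constant $\kappa>1$ that accounts for memory. The remedy is a slow stage. Its parameters do not depend on the particular process, and it brings the Bhattacharyya parameter below a threshold determined by $\kappa$. In decoding, each block is summarized by a table indexed by its two boundary states [19].

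Our two stages act on a different parameter; no theorem of [17] is needed. The table of a block now consists of operators, which we store in a floating-point format called a *frame*. The *slack* of a frame measures how far its exponent overestimates the operators. Merging two blocks takes the slack from $\Phi$ to at most $\kappa\Phi^2$.

Our slow step splits the space into two branches with predetermined roles, and takes $\Phi$ to at most $\Phi/2+\gamma$. The slow stage therefore forgets the slack with which it started, at a rate common to all processes. In contrast to [17], we run it after every merge. The frames and the slow step are the main new ingredients. The balance between doubling and a fixed amount of repair resembles the subcritical Derrida–Retaux recursion [20].

Each step is an exact algebraic identity between operators of bounded norm. The whole construction is thus a formula of logarithmic depth, and one matrix inversion turns it into a circuit.

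### C. Paper roadmap

Section II fixes notation. Section III defines the transform and proves that the slack stays bounded; it involves no computation. Section IV converts the transform into circuits, and Section V extracts the desired quantities from a frame. Section VI chooses bases for the tables and proves Theorem 1. A reader interested only in the applications may go directly to Section VII.

## II. Notation and Basic Definitions

The operator, trace, and Hilbert–Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$, and $\|\cdot\|_2$. The entropy is $H(\rho)=-\operatorname{tr}\rho\ln\rho$. We write $|X\rangle=\sum_{i,j}X_{ij}|i\rangle|j\rangle$. This vector has length $\|X\|_2$, and $(A\otimes1)|X\rangle=|AX\rangle$. Identity factors and reorderings of registers are often left implicit.

Let $\Lambda(X)=\operatorname{tr}|X|^{1/2}$, the sum of the square roots of the singular values of $X$. Then

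$$
\begin{aligned}
\Lambda(X+X')&\le\Lambda(X)+\Lambda(X'),\\
\Lambda(AXB)&\le(\|A\|\|B\|)^{1/2}\Lambda(X),\\
\Lambda(X\otimes X')&=\Lambda(X)\Lambda(X').
\end{aligned}\tag{1}
$$

The first line is Rotfel'd's inequality [21, Ch. IV]. For $a,b\ge0$, the Powers–Størmer inequality [22] and the Araki–Lieb–Thirring inequality [23] give, respectively,

$$
\tfrac12\big(\operatorname{tr}a+\operatorname{tr}b-\|a-b\|_1\big)\le\operatorname{tr}a^{1/2}b^{1/2}\le\Lambda(ba).\tag{2}
$$

**Definition 1 (Matrix product operator).** Let $\mathcal S_0,\dots,\mathcal S_n$ be sets of size at most $D$, with $|\mathcal S_0|=|\mathcal S_n|=1$. For $s\in\mathcal S_{i-1}$ and $s'\in\mathcal S_i$, let $M_i(s,s')$ be a $2\times2$ matrix whose entries have rational real and imaginary parts. The *table* of the block $I=[i,j]$ is

$$
Y_I(s_{i-1},s_j)=\sum_{s_i,\dots,s_{j-1}}M_i(s_{i-1},s_i)\otimes\cdots\otimes M_j(s_{j-1},s_j).
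$$

The single entry $Y$ of the table of $[1,n]$ is a *matrix product operator* (MPO) of *bond dimension* $D$. If it is a density operator, it is an MPDO. Replacing the matrices by vectors defines a *matrix product state*.

Sites of any fixed dimension can be split into qubits at the cost of a constant factor in $D$.

Put $q=D^2$, and let $\mathcal Y_I$ be the span of the table of $I$. For adjacent blocks $I$ and $J$,

$$
\dim\mathcal Y_I\le q,\qquad \mathcal Y_{I\cup J}\subseteq\mathcal Y_I\otimes\mathcal Y_J.\tag{3}
$$

Throughout, a *constant* depends only on $D$. *Polynomial* means polynomial in the input length and $1/\delta$, with a constant exponent.

**Definition 2 (Available operator).** An operator $F$ between registers of polynomially many qubits is *available* if there is a polynomially bounded $\alpha$ with the following property. For every $\eta>0$, one can compute, in time polynomial also in $1/\eta$, a circuit $U$ with $\|F-\alpha\langle0|U|0\rangle\|\le\eta$. Here $|0\rangle$ and $\langle0|$ act on ancilla registers, possibly of different sizes. A vector is treated as an operator with no input qubits.

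We use three standard facts about such block-encodings [24].

- **(A1)** A matrix with polynomially many nonzero entries in each row and column is available if these entries are polynomially bounded and can be located and computed efficiently.
- **(A2)** Availability is preserved by taking an adjoint, a product of two operators, a linear combination with polynomially many polynomially bounded coefficients, or an inverse of polynomially bounded norm.
- **(A3)** If $F$ is available and $\|F\|\le1$, one may take $\alpha=1$.

Each use of (A2) can increase the cost by a polynomial factor, so we nest it only a constant number of times.

## III. The Transform

### A. Frames

A *list* is a tuple $(Y_1,\dots,Y_q)$ of operators on the qubits of a block, with $\|Y_x\|_1\le1$ for all $x$. Shorter tuples are padded with zeros.

**Definition 3 (Frame).** A *frame* for a list consists of an isometry $V$ from the block into a register $\mathcal K$, and a diagonal operator $K$ on $\mathcal K$ with integer entries. We write

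$$
\Sigma=4^K,\qquad C_x=\Sigma^{-1}VY_x,\qquad Z_x=\Sigma^{1/2}C_x,\qquad G_{xy}=C_xC_y^\dagger.
$$

The *slack* of the frame is $\Phi=\max_x\Lambda(\Sigma VY_x)$.

**Example 1.** Let $Y_1$ be diagonal, with positive entries $p(z)$ that sum to one. Take $V=1$ and $K(z)=\lceil\log_4p(z)\rceil$. Then $K$ is the exponent of $p$, the operator $C_1$ is its mantissa, and $\Phi\le2$. The choice $K=0$ also gives a bounded mantissa. Its slack, however, is $\sum_z\sqrt{p(z)}$, which can be exponentially large.

In general, $G_{xy}$ does not commute with $K$. We control it through an operator that does. Let $P_k$ be the projector on which $K=k$, and define the *bands*

$$
G_{xy}[\omega]=\sum_kP_{k+\omega}G_{xy}P_k,\qquad\omega\in\mathbb Z.
$$

Note that $G_{xy}[-\omega]=G_{yx}[\omega]^\dagger$. The weight $w(\omega)=(1+|\omega|)^2$ satisfies

$$
w(\omega+\omega')\le w(\omega)w(\omega'),\qquad\sum_{\omega\ge1}\frac1{w(\omega)}\le1,\qquad\max_{\omega\ge0}\frac{w(\omega)^2}{4^\omega}\le6.\tag{4}
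$$

Using an auxiliary register for $\omega$, put

$$
\Gamma_{xy}=\sum_{\omega\ge0}w(\omega)\,|\omega\rangle\otimes G_{xy}[\omega],\qquad Q=\sum_{x,y}\Gamma_{xy}^\dagger\Gamma_{xy}.
$$

The operator $Q$ is a sum of terms $w(\omega)^2G_{xy}[\omega]^\dagger G_{xy}[\omega]$, so it commutes with $K$. We call the frame *normalized* if $\|Q\|\le1$. This holds, in particular, if $\|\Gamma_{xy}\|\le1/q$ for all $x,y$.

**Lemma 2.** *A normalized frame satisfies*

$$
\|G_{xy}[\omega]\|\le\frac1{w(\omega)},\qquad\|C_x\|^2\le3,\qquad\|Z_x\|_2^2\le2,\qquad\operatorname{tr}(\Sigma Q)\le36q^2.
$$

*Proof:* The first bound follows from $\|\Gamma_{xy}\|\le1$ when $\omega\ge0$, and by taking adjoints when $\omega<0$. Summing it over $\omega$ gives $\|C_x\|^2=\|G_{xx}\|\le3$. Next,

$$
\|Z_x\|_2^2=\operatorname{tr}(C_x^\dagger VY_x)\le\|C_x\|\,\|Y_x\|_1\le2.
$$

Finally, by the last inequality in (4),

$$
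\begin{aligned}
\operatorname{tr}(\Sigma Q)&=\sum_{x,y}\sum_{\omega\ge0}\sum_kw(\omega)^24^k\|P_{k+\omega}G_{xy}P_k\|_2^2\\
&\le6\sum_{x,y}\sum_{l,k}4^l\|P_lG_{xy}P_k\|_2^2
=6\sum_{x,y}\|Z_xC_y^\dagger\|_2^2\le36q^2.\qquad\blacksquare
\end{aligned}
$$

The bound on $\operatorname{tr}(\Sigma Q)$ does not involve the slack. However wasteful the frame is, the directions on which $Q$ is appreciable have bounded total weight under $\Sigma$.

### B. Slow stage

The slow step raises the exponent on those directions and lowers it on the others. Fix a rational $\varepsilon>0$ and an integer $r\ge1$ such that

$$
16\sqrt\varepsilon+16^{-r}+4^{2-r}(r+2)^2\le1/q.\tag{5}
$$

Given a normalized frame, let

$$
R_0=(1+\mathrm iQ^2/\varepsilon^2)^{-1},\qquad R_1=1-R_0.\tag{6}
$$

These contractions commute with $K$. Evaluating them on the eigenvalues of $Q$ shows that

$$
R_0^\dagger R_0+R_1^\dagger R_1=1,\qquad R_0QR_0^\dagger\le\varepsilon,\qquad|R_1|^{1/2}\le Q/\varepsilon.\tag{7}
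$$

Put $e_0=-1$ and $e_1=r$. The *slow step* adds one qubit and produces the following frame for the same list:

$$
V'=\sum_{j=0}^1|j\rangle\otimes R_jV,\qquad K'=\sum_{j=0}^1|j\rangle\langle j|\otimes(K+e_j).\tag{8}
$$

By (7), $V'$ is an isometry. Moreover,

$$
C_x'=\sum_j4^{-e_j}|j\rangle\otimes R_jC_x,\qquad Z_x'=\sum_j2^{-e_j}|j\rangle\otimes R_jZ_x.\tag{9}
$$

**Lemma 3.** *The slow step takes a normalized frame to a normalized frame, and*

$$
\Phi'\le\tfrac12\Phi+\gamma,\qquad\text{where }\gamma=2^{r+6}q^2/\varepsilon.
$$

*Proof:* We begin with normalization. For an integer $\Delta$, define

$$
\Gamma^{\Delta}_{xy}=\sum_{\omega\ge0}w(\omega)|\omega\rangle\otimes G_{xy}[\omega-\Delta].
$$

Since the $R_j$ commute with $K$, equations (8) and (9) give

$$
\Gamma'_{xy}=\sum_{j,j'}4^{-e_j-e_{j'}}\,|j\rangle\langle j'|\otimes R_j\,\Gamma_{xy}^{\,e_j-e_{j'}}R_{j'}^\dagger.\tag{10}
$$

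Separating the nonnegative bands from the negative ones, we have

$$
\Gamma^\Delta_{xy}=\Bigg(\sum_{\mu\ge\max\{0,-\Delta\}}\frac{w(\mu+\Delta)}{w(\mu)}|\mu+\Delta\rangle\langle\mu|\Bigg)\Gamma_{xy}
+\sum_{\mu=1}^{\Delta}\frac{w(\Delta-\mu)}{w(\mu)}|\Delta-\mu\rangle\otimes\big(\langle\mu|\Gamma_{yx}\big)^\dagger.\tag{11}
$$

The second sum is empty if $\Delta\le0$. By (4), each of the two parts has norm at most $w(\Delta)$.

We can now bound the four terms of (10).

- The term $j=j'=0$ has norm at most $16\|\Gamma_{xy}R_0^\dagger\|\le16\sqrt\varepsilon$. Here we used $\Gamma_{xy}^\dagger\Gamma_{xy}\le Q$ and (7).
- The term $j=j'=1$ has norm at most $16^{-r}$.
- Each of the two remaining terms has $|\Delta|=r+1$, and so has norm at most $4^{1-r}\cdot2(r+2)^2$.

Thus $\|\Gamma'_{xy}\|\le1/q$ by (5), and the new frame is normalized.

We turn to the slack. Since $VY_x=\Sigma C_x$,

$$
\Sigma'V'Y_x=\tfrac14|0\rangle\otimes R_0\Sigma VY_x+4^r|1\rangle\otimes R_1\Sigma^2C_x.
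$$

Therefore,

$$
\begin{aligned}
\Lambda(\Sigma'V'Y_x)&\overset{(a)}\le\tfrac12\Phi+2^r\|C_x\|^{1/2}\operatorname{tr}\big(\Sigma|R_1|^{1/2}\big)\\
&\overset{(b)}\le\tfrac12\Phi+2^r\,3^{1/4}\cdot36q^2/\varepsilon\le\tfrac12\Phi+\gamma,
\end{aligned}
$$

where (a) follows from (1) and the commutation of $R_1$ with $\Sigma$, and (b) follows from (7) and Lemma 2. ∎

### C. Fast stage

Consider two adjacent blocks with lists and normalized frames, marked by superscripts $(1)$ and $(2)$. Let a list on their union be given by

$$
Y_x=\sum_{y,z}c_{xyz}\,Y^{(1)}_y\otimes Y^{(2)}_z,\qquad|c_{xyz}|\le16.\tag{12}
$$

Fix an integer $f$ with $24\,(16q^2)^2\,16^{-f}\le1/q$. The *fast step* produces the frame

$$
V=V^{(1)}\otimes V^{(2)},\qquad K=K^{(1)}+K^{(2)}+f.
$$

For this frame,

$$
C_x=4^{-f}\sum_{y,z}c_{xyz}C^{(1)}_y\otimes C^{(2)}_z,\qquad Z_x=2^{-f}\sum_{y,z}c_{xyz}Z^{(1)}_y\otimes Z^{(2)}_z.\tag{13}
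$$

**Lemma 4.** *The fast step produces a normalized frame, and*

$$
\Phi\le\kappa\,\Phi^{(1)}\Phi^{(2)},\qquad\text{where }\kappa=2^{f+2}q^2.
$$

*Proof:* The bound on $\Phi$ is immediate from (1) and (12).

By (13), each $\Gamma_{xx'}$ is a linear combination of operators of the form

$$
\sum_{i+j\ge0}w(i+j)\,|i+j\rangle\otimes G^{(1)}_{yy'}[i]\otimes G^{(2)}_{zz'}[j].\tag{14}
$$

The moduli of the coefficients sum to at most $(16q^2)^216^{-f}$. It therefore suffices to bound the norm of (14) by $24$.

Introduce a register for $j$, and let

$$
|u\rangle=\sum_j\frac{|j\rangle}{1+|j|},\qquad
F=\sum_j|j\rangle\langle j|\otimes w(j)G^{(2)}_{zz'}[j],
$$

$$
W=\sum_j|j\rangle\langle j|\otimes\sum_{i\ge|j|}\frac{w(i+j)}{w(i)}|i+j\rangle\langle i|.
$$

We have $\langle u|u\rangle\le3$ by (4), and $\|F\|\le1$ by Lemma 2. Also $\|W\|\le4$, because $0\le i+j\le2i$ whenever $i\ge|j|$. The terms of (14) with $i\ge|j|$ sum to

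$$
\langle u|\,W\,\Gamma^{(1)}_{yy'}\,F\,|u\rangle,\tag{15}
$$

which has norm at most $12$. The remaining terms are those with $j\ge|i|$ and $j\ne i$. They have the same form, with the two blocks exchanged and the terms $i=j$ omitted from $W$. They also contribute at most $12$. ∎

### D. Combining the stages

Put

$$
\Phi_*=2\gamma+1,\qquad t=\lceil\log_2(\kappa\Phi_*^2)\rceil.
$$

A normalized frame is *tight* if $\Phi\le\Phi_*$, and *loose* if $\Phi\le\kappa\Phi_*^2$. The *slow stage* consists of $t$ slow steps.

**Proposition 5.** *A fast step takes two tight frames to a loose frame. The slow stage takes a loose frame to a tight frame. Every list on one qubit has the loose frame $V=1$, $K=f$.*

*Proof:* The first claim is Lemma 4. For the second, iterating Lemma 3 bounds the slack by $2^{-t}\kappa\Phi_*^2+2\gamma\le\Phi_*$. For the third, $\|\Gamma_{xy}\|\le16^{-f}\le1/q$ and $\Phi\le2^f\sqrt2\le\kappa$. ∎

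The *transform* works on a balanced binary tree of blocks. It starts with the one-qubit frames, and alternates slow stages and fast steps up to the root. The lists at the vertices are chosen in Section VI.

The parameters $\varepsilon,r,f,t$ depend only on $D$. Each vertex adds at most $t$ qubits and changes the exponent by at most $f+tr$. Hence every frame has $O(n)$ qubits and $\|K\|=O(n)$. The entries of $K$ are easy to compute from the added qubits. Bands vanish outside a range of size $O(n)$, so we restrict all band registers to $O(\log n)$ qubits.

## IV. Circuits for the Transform

Applying (A2) at each of the $O(\log n)$ levels would not give a polynomial bound. We instead compile all the levels together.

**Definition 4 (Bounded formula).** An *elementary* operator is an explicitly given matrix with $O(\log n)$ input qubits and $O(\log n)$ output qubits. A *formula* is a tree whose leaves are elementary operators. Its gates are binary sums, binary products, inverses, adjoints, and tensor products with an identity. The formula is *bounded* if the values of all its subformulas have norm at most a constant.

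**Lemma 6.** *The value of a bounded formula of depth $O(\log n)$, on polynomially many qubits, is available.*

The proof is in the Appendix. It adds norm estimates to the classical linearization of formulas [25], [26]. Related ways of composing quantum algorithms without repeated error reduction are developed in [27].

We call $V$, $C_x$, $|Z_x\rangle$, and $\Gamma_{xy}$ the *data* of a frame. Neither $K$ nor $\Sigma$ is among the data, since their norms are not bounded by a constant.

**Proposition 7.** *The data of every frame produced by the transform are available.*

*Proof:* The data of the one-qubit frames are elementary. We claim that the data after any step are given by formulas of constant depth in elementary operators and the data before the step.

For a slow step, these formulas are the definition of $Q$, together with (6) and (8)–(11). For a fast step, they are $V=V^{(1)}\otimes V^{(2)}$, (13), and (15) with its mirror image. A tensor product is written as $(X\otimes1)(1\otimes X')$. The operator $F$ in (15) is

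$$
F=E\big(1\otimes\Gamma^{(2)}_{zz'}\big)+J\Big(E\big(1\otimes\Gamma^{(2)}_{z'z}\big)\Big)^\dagger J^\dagger,
$$

where

$$
E=\sum_{j\ge0}|j\rangle\langle j|\otimes\langle j|,\qquad J=\sum_{j>0}|-j\rangle\langle j|
$$

are elementary contractions. This proves the claim.

All elementary operators in these formulas have constant norm. The only inverse is $R_0$, a contraction. By Lemma 2, the data entering every step have norm at most $2$, regardless of the level. Hence all intermediate values are bounded by one constant. Substituting the formulas into one another gives bounded formulas of depth $O(\log n)$, and Lemma 6 applies. ∎

## V. Reading Out a Frame

In this section, $(Y)$ is a one-element list with a loose frame whose data are available. We drop the indices $x,y$. For a parameter $\theta\in(0,1]$, put

$$
a=(VYY^\dagger V^\dagger)^{1/2},\qquad S=(a^2+\theta^2\Sigma^2)^{1/2},\qquad\tau=\operatorname{tr}(a^2S^{-1}).
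$$

Thus $\operatorname{tr}a=\|Y\|_1$, and $S$ is a regularization of $a$. We first show that bounded slack makes this regularization harmless.

**Lemma 8.** $\;\|Y\|_1-\sqrt\theta\,\Phi\le\tau\le\|Y\|_1$.

*Proof:* Let $b=\theta\Sigma$. Operator monotonicity of the square root gives $S\ge a$ and $S\ge b$. The first inequality yields $a^{1/2}S^{-1}a^{1/2}\le1$, and so $\tau\le\operatorname{tr}a$. Likewise, $\operatorname{tr}(b^2S^{-1})\le\operatorname{tr}b$. Hence

$$
\tau=\operatorname{tr}S-\operatorname{tr}(b^2S^{-1})\ge\operatorname{tr}S-\operatorname{tr}b.
$$

Let $P$ project onto the positive part of $a-b$. The block row $(a\ \ b)$ has trace norm $\operatorname{tr}S$, and the block column with entries $P$ and $1-P$ is an isometry. Therefore $\operatorname{tr}S\ge\operatorname{tr}aP+\operatorname{tr}b(1-P)$. Using (2),

$$
\tau\ge\operatorname{tr}(a-b)P=\tfrac12\big(\operatorname{tr}a-\operatorname{tr}b+\|a-b\|_1\big)\ge\operatorname{tr}a-\sqrt\theta\,\Lambda(\Sigma a).
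$$

Finally, $\Sigma a$ and $\Sigma VY$ have the same nonzero singular values, so $\Lambda(\Sigma a)=\Phi$. ∎

Define

$$
\Psi=S^{-1/2}VY=\big(S^{-1/2}\Sigma^{1/2}\big)Z,\qquad T=V^\dagger S^{-1}VY=V^\dagger\big(S^{-1}\Sigma\big)C.\tag{16}
$$

Since $S^{-1}a^2S^{-1}\le1$, we have

$$
\|T\|\le1,\qquad\|\Psi\|_2^2=\operatorname{tr}(T^\dagger Y)=\tau.\tag{17}
$$

**Lemma 9.** *Suppose that $Y$ is a density operator $\rho$, and let $\zeta=1-\tau$. Then*

$$
\|\Psi-V\sqrt\rho\,\|_2^2\le2\zeta,\qquad
\big|H(\rho)+\operatorname{tr}(a\ln S)\big|=O\big((n+\ln(1/\theta))\sqrt\zeta\big).
$$

*Proof:* Here $a=V\rho V^\dagger$. Let $(p_i,|\alpha_i\rangle)$ be the eigenpairs of $a$, and let $(\sigma_j,|\beta_j\rangle)$ be those of $S$. Draw $(i,j)$ with probability $p_i|\langle\alpha_i|\beta_j\rangle|^2$, and put $\xi=p_i/\sigma_j$. Then $\mathbb E\,\xi^m=\operatorname{tr}(a^{1+m}S^{-m})$ for $m>0$. In particular, $\mathbb E\,\xi=\tau$. Also $\mathbb E\,\xi^2\le1$, because $aS^{-2}a\le1$.

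For every $\xi\ge0$,

$$
2\sqrt\xi-3\xi+\xi^2=\sqrt\xi\,(\sqrt\xi-1)^2(\sqrt\xi+2)\ge0.
$$

The inner product of $\Psi$ and $V\sqrt\rho$ is $\operatorname{tr}(a^{3/2}S^{-1/2})=\mathbb E\sqrt\xi$, which is therefore at least $(3\tau-1)/2$. The squared distance is at most $\tau+1-(3\tau-1)=2\zeta$.

For the second claim, $H(\rho)+\operatorname{tr}(a\ln S)=-\mathbb E\ln\xi$. We have $\mathbb E(1-\xi)^2\le2\zeta$, and hence $\mathbb P(\xi<1/2)\le8\zeta$. Since $|\ln\xi|\le2|1-\xi|$ for $\xi\ge1/2$, the Cauchy–Schwarz inequality gives

$$
\mathbb E|\ln\xi|\le2\sqrt{2\zeta}+\big(8\zeta\,\mathbb E\ln^2\xi\big)^{1/2}.
$$

At most $2^n$ of the $p_i$ are nonzero, so $\sum_ip_i\ln^2p_i=O(n^2)$. Moreover, $\theta^2\Sigma^2\le S^2\le4\Sigma^2$ and $\|K\|=O(n)$, so $|\ln\sigma_j|=O(n+\ln(1/\theta))$. The claim follows. ∎

The operator $S$ may have an exponentially large condition number. Relative to $\Sigma$, however, it is well conditioned, and $\Sigma$ is a known diagonal matrix.

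**Lemma 10.** *If $1/\theta$ is polynomially bounded, then $S^{-1/2}\Sigma^{1/2}$, $S^{-1}\Sigma$, and $\ln S$ are available.*

*Proof:* For $\lambda>0$, define

$$
u=\Sigma(\Sigma^2+\lambda^2)^{-1/2},\qquad v=\lambda(\Sigma^2+\lambda^2)^{-1/2},\qquad N=u(G+\theta^2)u+v^2.
$$

Then $u^2+v^2=1$ and $0\le G\le3$, so $\theta^2\le N\le4$. Since $a^2=\Sigma G\Sigma$,

$$
S^2+\lambda^2=(\Sigma^2+\lambda^2)^{1/2}N(\Sigma^2+\lambda^2)^{1/2}.
$$

For $\sigma>0$ and $m\in\{1/2,1\}$, we have the scalar identities

$$
\sigma^{-m}=\frac{2\sin(\pi m/2)}\pi\int_0^\infty\frac{\lambda^{1-m}\,d\lambda}{\sigma^2+\lambda^2},\qquad
\ln\sigma=\int_0^\infty\Big(\frac{\lambda}{1+\lambda^2}-\frac{\lambda}{\sigma^2+\lambda^2}\Big)d\lambda.
$$

Applied to $S$, they become

$$
\begin{aligned}
S^{-m}\Sigma^m&=\frac{2\sin(\pi m/2)}\pi\int_0^\infty vN^{-1}u^mv^{1-m}\,\frac{d\lambda}\lambda,\\
\ln S&=\int_0^\infty\Big(\frac{\lambda^2}{1+\lambda^2}-vN^{-1}v\Big)\frac{d\lambda}\lambda.
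\end{aligned}
$$

Use $\ell=\ln\lambda$ as the variable of integration. We have $du/d\ell=-uv^2$ and $dv/d\ell=vu^2$, so the integrands have derivatives of norm $O(\theta^{-4})$. Since $u\le\Sigma/\lambda$ and $v\le\lambda\Sigma^{-1}$, the integrands themselves have norm at most $\theta^{-2}e^{O(n)-|\ell|/2}$. A Riemann sum with $\operatorname{poly}(n,1/\theta,1/\eta)$ terms therefore has error at most $\eta$.

In each term, the diagonal factors are available by (A1). The operators $G=CC^\dagger$, $N$, and $N^{-1}$ are available by (A2). So are the terms and their sum. ∎

**Proposition 11.** *From a loose frame with available data for the list $(Y)$, one can do the following in quantum polynomial time, with failure probability at most $\delta$.*

1. *Estimate $\|Y\|_1$ to within $\delta$.*
2. *Produce a circuit whose block $T'$ satisfies $\operatorname{Re}\operatorname{tr}(T'^\dagger Y)\ge\|Y\|_1-\delta$.*
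3. *If $Y$ is a density operator, produce the outputs in items 1 and 2 of Theorem 1.*

*Proof:* The slack is bounded by a constant. An inverse-polynomial $\theta$ thus makes the errors in Lemmas 8 and 9 smaller than any prescribed inverse polynomial. By Lemma 10 and (16), $|\Psi\rangle$ and $T$ are available. Both have norm at most one, so (A3) applies to them.

In the circuit for $|\Psi\rangle$, the ancillas are found to be zero with probability close to $\tau$. Sampling this event proves the first claim. The second follows from (17) and Lemma 8.

For the third, apply (A3) to $|V^\dagger\Psi\rangle$. By Lemma 9, the output of the resulting circuit has overlap close to one with $|0\rangle|\sqrt\rho\rangle$. Then run Hadamard tests of the circuit for $V^\dagger(\ln S)V$ on the prepared copies of $\rho$. Polynomially many tests estimate $\operatorname{tr}(a\ln S)$, and hence $H(\rho)$. ∎

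## VI. Choosing the Lists

It remains to find lists that satisfy (12). The tables themselves are unsuitable, since their entries may be nearly linearly dependent. We choose the lists from the leaves upward, using Proposition 11 to measure trace norms.

**Definition 5 (Balanced basis).** A basis $(Y_x)$ of $\mathcal Y_I$ is *balanced* if $\|Y_x\|_1\le1$ for all $x$, and every $X=\sum_xc_xY_x$ satisfies $\max_x|c_x|\le4\|X\|_1$.

Suppose that adjacent blocks $I$ and $J$ have balanced bases. By the Hahn–Banach theorem, each coordinate functional has the form $X\mapsto\operatorname{tr}(FX)$ with $\|F\|\le4$. The tensor products of these functionals are the coordinate functionals of the product basis. Hence every $X\in\mathcal Y_I\otimes\mathcal Y_J$, with coordinates $c_{yz}$, satisfies

$$
\tfrac1{16}\max_{y,z}|c_{yz}|\le\|X\|_1\le\sum_{y,z}|c_{yz}|.\tag{18}
$$

In particular, by (3), every list in $\mathcal Y_{I\cup J}$ satisfies (12).

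**Lemma 12.** *Suppose that adjacent blocks $I$ and $J$ have balanced bases and tight frames produced by the transform. Then a balanced basis of $\mathcal Y_{I\cup J}$ can be found in quantum polynomial time, with failure probability at most $\delta/(2n)$.*

*Proof:* We follow the maximal-volume proof of Auerbach's lemma. Work in the coordinates of the product basis, in which the table of $I\cup J$ can be computed exactly. Gram–Schmidt orthogonalization, followed by scaling by powers of two, gives an orthogonal rational basis of $\mathcal Y_{I\cup J}$ with Euclidean lengths in $[1/2,1]$.

By (18), the Euclidean norm and the trace norm agree up to constant factors. A grid of constant mesh and extent in this basis therefore gives a set $\mathcal N$ of constant size with the following property: every $X\in\mathcal Y_{I\cup J}$ with $\|X\|_1\le1$ is within $1/2$ of a point of $\mathcal N$ in trace norm.

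After division by a constant, each point of $\mathcal N$ forms a one-element list. A fast step gives it a loose frame, whose data are available by Proposition 7. Use Proposition 11 to estimate the trace norm of each original point to within $1/4$, and keep the points whose estimate is at most $7/4$. If all estimates are correct, then every point of norm at most $3/2$ is kept, and every kept point has norm at most $2$.

Every element of the unit ball is thus within $1/2$ of a kept point. Iterating this approximation shows that the kept points span the space. Among them, choose a basis of maximal volume. By Cramer's rule, all kept points have coordinates of modulus at most $1$ in this basis.

Let $\beta$ be the largest modulus of a coordinate on the unit ball. Then $\beta\le1+\beta/2$, so $\beta\le2$. Dividing the chosen basis by $2$ makes it balanced. ∎

*Proof of Theorem 1:* For a single qubit, the matrix entries are coordinates that satisfy (18), and trace norms can be computed classically. The procedure of Lemma 12 therefore gives balanced bases at the leaves. Proposition 5 gives them tight frames.

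Now move up the tree. At each vertex, choose a balanced basis by Lemma 12, and apply a fast step followed by the slow stage. By Proposition 5, the resulting frame is tight. All these choices succeed with probability at least $1-\delta/2$.

Each vertex performs a constant number of exact arithmetic operations on the coordinates from the level below. Bit lengths thus grow by at most a constant factor per level, and remain polynomial over the $O(\log n)$ levels.

At the root, the basis consists of one element $Y/c$, where $c$ is known and $1/4\le\|Y/c\|_1\le1$. Its frame has available data by Proposition 7. Apply Proposition 11 with $\delta/8$ in place of $\delta$. Multiplying the estimate by $|c|$ gives item 3, and multiplying the circuit by the phase of $c$ gives item 4.

If $Y$ is a density operator $\rho$, we also use the list $(\rho)$ at the root. It satisfies (12) by (18), so it has a loose frame with available data. Proposition 11 then gives items 1 and 2. ∎

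## VII. Applications

### A. Entropies and distances

Marginals and partial transposes of an MPO, on arbitrary subsets of qubits, have bond dimension at most $D$. A difference of two MPOs has bond dimension at most $2D$. Whether an MPO is zero can be checked classically from its Hilbert–Schmidt norm.

**Corollary 13.** *For MPDOs $\rho$ and $\sigma$ of fixed bond dimension, the following tasks take quantum polynomial time.*

1. *Estimating the conditional mutual information or the logarithmic negativity between arbitrary subsets, to within $\delta$.*
2. *Estimating $\|\rho-\sigma\|_1$ to relative error $\delta$.*
3. *Distinguishing $\rho$ from $\sigma$, given one copy and equal priors, with success probability at least $\frac12+\frac{1-\delta}4\|\rho-\sigma\|_1$.*

*Proof:* The first two claims follow from items 2 and 3 of Theorem 1. For the third, apply item 4 to $Y=\rho-\sigma$. A Hadamard test of $U$ has outcomes $\pm1$, and their means under $\rho$ and $\sigma$ differ by $\operatorname{Re}\operatorname{tr}(T^\dagger Y)$. ∎

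An entropy rate is approximated in [17] by the entropy in a finite window. We can do the same without assuming forgetfulness, since windows of polynomial length are now affordable.

**Corollary 14.** *Consider a translation-invariant state whose $n$-site marginals $\rho_n$ are MPDOs, specified by one repeated tensor and two boundary vectors of fixed bond dimension. Its entropy rate $h=\lim_nH(\rho_n)/n$ can be estimated to within $\delta$ in quantum polynomial time.*

*Proof:* Split $\rho_{m+n}$ into blocks of lengths $m$ and $n$. The operators $\operatorname{tr}_2[(1\otimes F)\rho_{m+n}]$, with $F$ Hermitian, form a real space of dimension at most $D$. By Auerbach's lemma and the Hahn–Banach theorem, this space has a basis $(A_x)$ with $\|A_x\|_1=1$ whose coordinate functionals are given by Hermitian contractions $F_x$. Then

$$
\rho_{m+n}=\sum_xA_x\otimes B_x,\qquad B_x=\operatorname{tr}_1[(F_x\otimes1)\rho_{m+n}],\qquad-\rho_n\le B_x\le\rho_n.
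$$

Hence $\rho_{m+n}\le\sum_x|A_x|\otimes\rho_n\le D\,\sigma\otimes\rho_n$ for some state $\sigma$. The mutual information between the two blocks is therefore at most $\ln D$.

It follows that $H(\rho_n)-\ln D$ is superadditive, while $H(\rho_n)$ is subadditive. Thus

$$
0\le H(\rho_n)/n-h\le(\ln D)/n.
$$

Apply item 2 of Theorem 1 with $n=1+\lceil2(\ln D)/\delta\rceil$ and accuracy $\delta/2$. ∎

### B. Uhlmann transformations and decoding

Write $\mathsf F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$.

**Corollary 15.** *Let $|\psi\rangle$ and $|\varphi\rangle$ be the normalizations of two nonzero matrix product states of fixed bond dimension. Partition their qubits arbitrarily into $A$ and $B$. In quantum polynomial time, one can find a circuit $U$, acting on $B$ and ancillas, such that*

$$
\operatorname{Re}\langle\varphi,0|U|\psi,0\rangle\ge(1-\delta)\,\mathsf F(\psi_A,\varphi_A).
$$

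*Proof:* Up to a positive scalar, $Y=\operatorname{tr}_A|\varphi\rangle\langle\psi|$ is an MPO of fixed bond dimension. By Uhlmann's theorem, $\|Y\|_1=\mathsf F(\psi_A,\varphi_A)$. Also $\langle\varphi|T|\psi\rangle=\operatorname{tr}(TY^\dagger)$ for every $T$ on $B$. If $Y=0$, any circuit will do. Otherwise, apply item 4 of Theorem 1. ∎

Consider finally an encoder followed by a noisy channel. Let $|\psi\rangle_{RBE}$ be the purified Choi state of their composition, with reference $R$, receiver $B$, and environment $E$. It is a matrix product state of fixed bond dimension when, for example, a convolutional encoder is followed by a channel with finite quantum memory. The noise need not be of Pauli type.

**Corollary 16.** *Suppose that $|\psi\rangle_{RBE}$ is given as a matrix product state of fixed bond dimension, and that some decoder has entanglement fidelity at least $1-e$. Then a decoder with entanglement fidelity at least $1-4e-2\delta$ can be found and run in quantum polynomial time.*

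*Proof:* We use the standard decoupling reduction [28]. Let $\pi_R$ be maximally mixed. The assumed decoder gives a state $\sigma_E$ with $\mathsf F(\psi_{RE},\pi_R\otimes\sigma_E)^2\ge1-e$. Monotonicity and the triangle inequality for the distance $\sqrt{1-\mathsf F^2}$ then give

$$
\mathsf F(\psi_{RE},\pi_R\otimes\psi_E)^2\ge1-4e.
$$

Give the receiver two fresh registers $R'$ and $L$, each the size of $R$. Let $|\varphi\rangle$ consist of $|\psi\rangle_{R'BE}$ together with Bell pairs between $R$ and $L$. When corresponding qubits of $R$, $R'$, and $L$ are placed next to one another, $|\varphi\rangle$ has fixed bond dimension. Its marginal on $RE$ is $\pi_R\otimes\psi_E$.

Apply Corollary 15 with $A=RE$, and output $L$. The entanglement fidelity is at least the squared overlap with $|\varphi,0\rangle$, which is at least $1-4e-2\delta$. ∎

## Appendix: Proof of Lemma 6

Move all adjoints and tensor products with identities down to the leaves. This does not change the norm of any subformula. Let $c\ge1$ bound these norms.

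For each subformula, with value $F$, we construct an invertible block matrix $L$, a block row $\mathsf a$, and a block column $\mathsf b$ such that $F=\mathsf aL^{-1}\mathsf b$. The blocks of $\mathsf a$ and $\mathsf b$ are zeros and identities. We track

$$
g=\max\{1,\|\mathsf aL^{-1}\|,\|L^{-1}\mathsf b\|\},\qquad\mu=\|L^{-1}\|.
$$

*Case 1: a leaf.* Take

$$
L=\begin{pmatrix}1&-F\\0&1\end{pmatrix},\qquad\mathsf a=(1\ \ 0),\qquad\mathsf b=\begin{pmatrix}0\\1\end{pmatrix}.
$$

Then $g,\mu\le2c$.

*Case 2: $F=F_1+F_2$.* Take $L=L_1\oplus L_2$ and $\mathsf a=(\mathsf a_1\ \ \mathsf a_2)$, and let $\mathsf b$ stack $\mathsf b_1$ above $\mathsf b_2$.

*Case 3: $F=F_1F_2$.* Take $\mathsf a=(\mathsf a_1\ \ 0)$, let $\mathsf b$ stack $0$ above $\mathsf b_2$, and take

$$
L=\begin{pmatrix}L_1&-\mathsf b_1\mathsf a_2\\0&L_2\end{pmatrix},\qquad
L^{-1}=\begin{pmatrix}L_1^{-1}&L_1^{-1}\mathsf b_1\mathsf a_2L_2^{-1}\\0&L_2^{-1}\end{pmatrix}.
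$$

Here $\mathsf aL^{-1}=(\mathsf a_1L_1^{-1}\ \ F_1\mathsf a_2L_2^{-1})$, and $L^{-1}\mathsf b$ has the blocks $L_1^{-1}\mathsf b_1F_2$ and $L_2^{-1}\mathsf b_2$.

*Case 4: $F=F_1^{-1}$.* Take $\mathsf a=(0\ \ 1)$, $\mathsf b=\mathsf a^\dagger$, and

$$
L=\begin{pmatrix}L_1&-\mathsf b_1\\\mathsf a_1&0\end{pmatrix},\qquad
L^{-1}=\begin{pmatrix}L_1^{-1}-L_1^{-1}\mathsf b_1F\mathsf a_1L_1^{-1}&L_1^{-1}\mathsf b_1F\\-F\mathsf a_1L_1^{-1}&F\end{pmatrix}.
$$

Let $\bar g$ and $\bar\mu$ be the maxima of $g$ and $\mu$ over the arguments of a gate. In each of Cases 2–4, the expressions above give

$$
g\le2c\,\bar g,\qquad\mu\le\bar\mu+4c\,\bar g^{\,2}.
$$

At depth $h$, therefore, $g\le(2c)^{h+1}$ and $\mu=2^{O(h)}$.

For $h=O(\log n)$, the final matrix $L$ has polynomially many block rows and block columns. Up to sign and a reordering of qubits, each nonzero block is an identity or an elementary operator tensored with an identity. Pad $L$ with an identity block so that its dimension is a power of two. Then $L$, $\mathsf a$, and $\mathsf b$ are available by (A1). Since $\|L^{-1}\|$ is polynomially bounded, $F=\mathsf aL^{-1}\mathsf b$ is available by (A2). ∎

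## References

[1] M. Fannes, B. Nachtergaele, and R. F. Werner, "Finitely correlated states on quantum spin chains," *Commun. Math. Phys.*, vol. 144, 1992.

[2] F. Verstraete, J. J. García-Ripoll, and J. I. Cirac, "Matrix product density operators: Simulation of finite-temperature and dissipative systems," *Phys. Rev. Lett.*, vol. 93, 207204, 2004.

[3] C. Schön, E. Solano, F. Verstraete, J. I. Cirac, and M. M. Wolf, "Sequential generation of entangled multiqubit states," *Phys. Rev. Lett.*, vol. 95, 110503, 2005.

[4] G. De las Cuevas, N. Schuch, D. Pérez-García, and J. I. Cirac, "Purifications of multipartite states: Limitations and constructive methods," *New J. Phys.*, vol. 15, 123021, 2013.

[5] M. Fanizza, J. Lumbreras, and A. Winter, "Quantum theory in finite dimension cannot explain every general process with finite memory," *Commun. Math. Phys.*, vol. 405, 2024.

[6] M. Kliesch, D. Gross, and J. Eisert, "Matrix-product operators and states: NP-hardness and undecidability," *Phys. Rev. Lett.*, vol. 113, 160503, 2014.

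[7] F. G. S. L. Brandão and M. J. Kastoryano, "Finite correlation length implies efficient preparation of quantum thermal states," *Commun. Math. Phys.*, vol. 365, 2019.

[8] C.-F. Chen, K. Kato, and F. G. S. L. Brandão, "Matrix product density operators: When do they have a local parent Hamiltonian?" arXiv:2010.14682.

[9] C. Hirche, I. George, T. Nuradha, and M. M. Wilde, "Conditional contraction coefficients and their applications to quantum networks," arXiv:2608.27171.

[10] D. C. Newsom and M. Levin, "An instability of the quantum Markov length," arXiv:2610.12929.

[11] A.-R. Negari, Y. Zou, and T. H. Hsieh, "Instability of Markov chains under infinitesimal coherent dissipation," arXiv:2610.18983.

[12] J. Watrous, "Limits on the power of quantum statistical zero-knowledge," in *Proc. FOCS*, 2002.

[13] J. Bostanci, Y. Efron, T. Metger, A. Poremba, L. Qian, and H. Yuen, "Unitary complexity and the Uhlmann transformation problem," arXiv:2306.13073.

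[14] A. Gilyén, S. Lloyd, I. Marvian, Y. Quek, and M. M. Wilde, "Quantum algorithm for Petz recovery channels and pretty good measurements," *Phys. Rev. Lett.*, vol. 128, 220502, 2022.

[15] C. Piveteau and J. M. Renes, "Efficient and optimal quantum state discrimination via quantum belief propagation," arXiv:2509.19441.

[16] G. Styliaris, R. Trivedi, and J. I. Cirac, "Quantum circuits for matrix-product unitaries," 2025.

[17] B. Shuval and I. Tal, "Universal polarization for processes with memory," arXiv preprint, Nov. 2018.

[18] E. Şaşoğlu and L. Wang, "Universal polarization," *IEEE Trans. Inf. Theory*, vol. 62, 2016.

[19] R. Wang, J. Honda, H. Yamamoto, R. Liu, and Y. Hou, "Construction of polar codes for channels with memory," in *Proc. IEEE Inf. Theory Workshop*, 2015.

[20] B. Derrida and M. Retaux, "The depinning transition in presence of disorder: A toy model," *J. Stat. Phys.*, vol. 156, 2014.

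[21] R. Bhatia, *Matrix Analysis*. Springer, 1997.

[22] R. T. Powers and E. Størmer, "Free states of the canonical anticommutation relations," *Commun. Math. Phys.*, vol. 16, 1970.

[23] H. Araki, "On an inequality of Lieb and Thirring," *Lett. Math. Phys.*, vol. 19, 1990.

[24] A. Gilyén, Y. Su, G. H. Low, and N. Wiebe, "Quantum singular value transformation and beyond," in *Proc. STOC*, 2019; arXiv:1806.01838.

[25] L. G. Valiant, "Completeness classes in algebra," in *Proc. STOC*, 1979.

[26] P. Hrubeš and A. Wigderson, "Non-commutative arithmetic circuits with division," *Theory of Computing*, vol. 11, 2015.

[27] A. Belovs, S. Jeffery, and D. Yolcu, "Taming quantum time complexity," *Quantum*, vol. 8, 2024.

[28] B. Schumacher and M. D. Westmoreland, "Approximate quantum error correction," *Quantum Inf. Process.*, vol. 1, 2002.
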